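\documentclass{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,xcolor,hyperref}
\usepackage{mdframed}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}
\newmdenv[backgroundcolor=green!10]{greenbox}
\newmdenv[backgroundcolor=gray!10]{graybox}
\newmdenv[backgroundcolor=blue!10]{bluebox}

\newcommand{\cost}{\texttt{cost}}
\newcommand{\dist}{\texttt{dist}}
\newcommand{\mult}{\texttt{mult}}
\newcommand{\rich}{\texttt{rich}}
\newcommand{\lev}{\texttt{lev}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ZZ}{\mathbb{Z}}

\title{New Upper and Lower Bounds for the Directed Flow-Cut Gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the worst-case flow-cut gap of $n$-node directed graphs lies between $n^{1/4-o(1)}$ and $O(n^{1/3-1/2000})$.
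The upper bound comes with a randomized polynomial-time rounding algorithm, and it shows that the exponent in the recent $n^{1/3+o(1)}$ bound of Bodwin and Samborska is not optimal.
The lower bound holds for acyclic graphs and improves the bound $\widetilde\Omega(n^{1/7})$ of Chuzhoy and Khanna (JACM '09).
It also gives a gap of $W^{1/3-o(1)}$ in terms of the total fractional cut weight $W$.
\end{abstract}

\section{Introduction}

For one source and one sink, the Min-Cut Max-Flow Theorem says that the cheapest cut certifies the largest flow exactly.
This fails once there are many demand pairs.
The largest total flow that can be routed between the pairs equals the cost of the cheapest \emph{fractional} multicut, which assigns weights so that every demand pair is at distance at least $1$.
An \emph{integral} multicut must actually disconnect every pair, and it can cost much more.
The largest ratio between the two optima is the \emph{flow-cut gap}.

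In undirected $n$-node graphs the gap is $\Theta(\log n)$ \cite{LR99,GVY96}.
In directed graphs it is polynomial in $n$, with an unknown exponent; Table~\ref{tbl:prior} gives the history.
To our knowledge, the best previous bounds are $\widetilde\Omega(n^{1/7})$, due to Chuzhoy and Khanna \cite{CK09}, and $n^{1/3+o(1)}$, due to Bodwin and Samborska \cite{BS26}.
We improve both exponents.

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{ll|ll}
\textbf{Upper bound} & \textbf{Citation} & \textbf{Lower bound} & \textbf{Citation}\\ \hline
$\widetilde O(n^{1/2})$, $O(n^{1/2})$ & \cite{CKR01}, \cite{Gupta03} & & \\
$\widetilde O(n^{11/23})$ & \cite{AAC07} & $\Omega(\log n)$ & \cite{LR99,GVY96}\\
$n^{1/3+o(1)}$ & \cite{BS26} & $\widetilde\Omega(n^{1/7})$ & \cite{CK09}, see also \cite{BHT23}\\
$n^{1/3-1/1947+o(1)}$ & \textbf{this paper} & $n^{1/4-o(1)}$ & \textbf{this paper}
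\end{tabular}
\caption{\label{tbl:prior}Bounds on the flow-cut gap of $n$-node directed graphs.}
\end{table}

\begin{greenbox}
\begin{theorem}[Upper Bound]\label{thm:upper}
With either edge or vertex capacities, every $n$-node directed instance has flow-cut gap at most
$n^{1/3-1/1947+o(1)} \le O(n^{1/3-1/2000})$.
A cut meeting this bound can be found in randomized polynomial time.
\end{theorem}
\end{greenbox}

\begin{greenbox}
\begin{theorem}[Lower Bound]\label{thm:lower}
With either edge or vertex capacities, there are $n$-node directed acyclic instances with flow-cut gap at least
$n^{1/4}\cdot 2^{-O(\sqrt{\log n}\,\log\log n)}$.
\end{theorem}
\end{greenbox}

The gain in Theorem~\ref{thm:upper} is numerically small, and we have not optimized it.
Its content is that instances near the $n^{1/3}$ bound are rigid enough to be cut by a different kind of rounding, one that ignores the demand pairs.
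We suspect that $1/4$ is the true exponent, but we do not prove this.

\subsection{Parametrization by Total Weight}

Bodwin and Samborska also bound the gap by $W^{1/2}n^{o(1)}$, where $W$ is the total weight of an optimal fractional cut.
We do not improve that upper bound.
Our lower bound instances have $W\le n^{3/4+o(1)}$, which limits how far it can be improved.

\begin{greenbox}
\begin{corollary}
There are instances with arbitrarily large $W\le n^{3/4+o(1)}$ and gap at least $n^{1/4-o(1)}\ge W^{1/3-o(1)}$.
In particular, no bound of the form $W^cn^{o(1)}$ holds with $c<1/3$.
\end{corollary}
\end{greenbox}

\subsection{Consequences for Nearby Problems}

\paragraph{Approximating Multicut.}
Solving the linear program and rounding it by Theorem~\ref{thm:upper} improves the ratio $n^{1/3+o(1)}$ of \cite{BS26}.

\begin{greenbox}
\begin{corollary}
Directed edge and vertex multicut have randomized polynomial-time $O(n^{1/3-1/2000})$-approximation algorithms.
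\end{corollary}
\end{greenbox}

\paragraph{Sparsest Cut and Low-Diameter Decompositions.}
The directed sparsest cut gap agrees with the flow-cut gap up to logarithmic factors \cite{AAC07}; see \cite[Section 1.2]{BS26}.
The same is true of the optimal loss of a weak low-diameter decomposition \cite[Section 3.5]{BS26}, by an argument adapted from \cite{BFHL25}.
Here a decomposition of loss $\alpha$ is a random edge set that cuts all pairs at one-way distance at least $1$, and contains each edge $e$ with probability at most $\alpha w(e)$.

\begin{greenbox}
\begin{corollary}
In the worst case over $n$-node directed graphs, the sparsest cut gap and the optimal loss of a weak low-diameter decomposition both lie between $n^{1/4-o(1)}$ and $O(n^{1/3-1/2000})$.
\end{corollary}
\end{greenbox}

\subsection{Organization}

Sections~\ref{sec:upper} and~\ref{sec:lower} prove Theorems~\ref{thm:upper} and~\ref{thm:lower}.
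They are independent of each other, including in their notation.
Each has an informal overview, which also identifies the ideas taken from earlier work.
The proofs are presented top-down, so a lemma in a gray box is used first and proved in a later subsection.

\section{Proof of the Upper Bound}\label{sec:upper}

\subsection{Setup, Notation, and Formal Statement}

Let $G=(V,E)$ have nonnegative node costs $\cost$ and node weights $w$, and let $\langle\cost,w\rangle=\sum_v\cost(v)w(v)$.
Call $(s,t)$ \emph{fractionally cut} if the internal nodes of every $s\leadsto t$ path have total weight at least $1$.
The vertex form of Theorem~\ref{thm:upper} asks for a set $X$ that contains an internal node of every path joining a fractionally cut pair, and has
\[
\cost(X)\le\langle\cost,w\rangle\cdot n^{216/649+o(1)}.
\]
Note that $216/649=1/3-1/1947$.
The edge form follows from \cite[Section 3.3]{BS26}, which reduces the rounding of an $n$-node edge instance to that of a vertex instance on $O(n\log n)$ nodes, in polynomial time and with a constant-factor loss.

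By adding isolated nodes, we may assume $n=\kappa^{649}$ for a sufficiently large integer $\kappa$. Set
\[
L=\kappa^{216},\qquad\text{so that } n=\kappa L^3,\qquad\text{and}\qquad \lambda=2^{\lceil\log^{2/3}n\rceil}.
\]
We write $a\lesssim b$ for $a\le 2^{O(\log^{1/3}n)}\,b$.
Thus $\lambda=n^{o(1)}$, while the factors hidden by $\lesssim$ are $\lambda^{o(1)}$.
The \emph{length} of a path is the total weight of its nodes other than the last, and $\dist$ is the resulting distance.
A \emph{component} is always a strongly connected component.

\begin{graybox}
\begin{lemma}\label{lem:main}
Suppose that $G$ has at most $n$ nodes, all weights are at most $1/3$, and $\langle\cost,w\rangle\le n$.
In expected polynomial time one can find a node set $X$ of cost $\lambda^{O(1)}n$ such that $G\setminus X$ has no $s\leadsto t$ path with $\dist_G(s,t)\ge L$.
\end{lemma}
\end{graybox}

\begin{proof}[Proof of Theorem~\ref{thm:upper}, assuming Lemma~\ref{lem:main}]
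If $\langle\cost,w\rangle=0$, delete all nodes of positive weight.
Otherwise, multiply the weights by $2L$ and rescale the costs so that $\langle\cost,w\rangle=n$.
Delete the nodes of weight above $1/3$, which costs at most $3n$, and apply Lemma~\ref{lem:main} to the remaining graph.
Let $(s,x_1,\dots,x_j,t)$ join a fractionally cut pair.
If no $x_a$ was removed by the first deletion, then $\dist(x_1,x_j)\ge 2L-1/3\ge L$, so the lemma deletes one of them.
In the original units, the total cost is $\lambda^{O(1)}L\langle\cost,w\rangle$.
\end{proof}

\subsection{Intuition for the Proof of Lemma~\ref{lem:main}}

We start from the framework of \cite{BS26}, which builds on the level cuts of Gupta \cite{Gupta03}.
Each demand pair has a distance function.
After level cuts for a random sample of the demands, few of these functions can increase much between two nodes that remain connected.
If the remaining demands still need large fractional cuts, then there are many long ``witness'' paths.
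A triangle-counting argument shows that this is impossible when $n\ll L^3$.
Our epochs, sampling step and witnesses, as well as Lemmas~\ref{lem:chain} and~\ref{lem:rich}, are adaptations of these ideas.

We have $n=\kappa L^3$, so counting triangles gives no contradiction.
We add two ingredients.

\paragraph{Near-Extremal Instances are Thin.}
We apply the triangle bound to subsets of the graph, at many scales.
This shows that the region between two nodes of a typical witness looks like a single path, up to factors of $\kappa^{O(1)}$.
It has about $L$ layers of $\kappa^{O(1)}$ nodes each.
Moreover, one global clock with $\kappa^{O(1)}L$ values increases along all of these regions.
The clock comes from removing long chains, in the spirit of the shortcut construction of Kogan and Parter \cite{KP22}.

\paragraph{Thin Regions can be Cut Obliviously.}
We delete the nodes whose clock values lie in a random set $Z$.
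Independent deletions would fail, because a path can sidestep them within a layer.
Deleting one long interval would also fail, because a path may be able to jump over it.
Instead we draw $Z$ from a multiplicative cascade \cite{Man74}, which is clustered at every scale.
The same $Z$ cuts all thin regions, so we pay for it only once.

\subsection{Main Algorithm}

Let $P$ be the set of \emph{demands} $i=(s_i,t_i)$ with $\dist_G(s_i,t_i)\ge L$.
Give each node the \emph{multiplicity} $\mult(v)=1+\lfloor\cost(v)w(v)\rfloor$, so that $\mult(V)\le 2n$.

\begin{definition}[States]
A \emph{state} consists of an induced subgraph $G_0$ of $G$, a number $\Delta>0$, and sets $V_i\subseteq V(G_0)$ for $i\in P$, such that every $s_i\leadsto t_i$ path in $G_0$ has length at least $\Delta$ under the weights $w\cdot 1_{V_i}$.
Its \emph{mass} is $M=\sum_i\mult(V_i)$.
\end{definition}

We start with $G_0=G$, $\Delta=L$ and $V_i=V$, so $M\le 2n^3$.
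We are done when $M=0$.
Each \emph{epoch} deletes some nodes, halves $\Delta$, and divides the mass by at least $\lambda$.
Hence there are $O(\log^{1/3}n)$ epochs, and always $L\lesssim\Delta\le L$.
Within an epoch, put
\[
\mu=\frac{nL}{M},\qquad \ell=\lfloor\Delta/18\rfloor,\qquad k=\lceil\ell/8\rceil,\qquad m=\lambda^{28}\kappa^3,\qquad U=\lambda^2m\kappa L .
\]
We will often use that $L/\ell\lesssim1$, so that any quantity $\lesssim L/\lambda$ is $o(\ell)$.

Let $f_i(v)$ be the minimum of $\Delta$ and the distance from $s_i$ to $v$ in $G_0$ under $w\cdot1_{V_i}$.
If $s_i$ has been deleted, then $f_i\equiv\Delta$.
Along an edge $(x,y)$, the function $f_i$ rises by at most $w(x)1_{V_i}(x)$.
So if a path starts with $f_i\le\theta$ and ends with $f_i>\theta$, then the node $x$ just before its first node with $f_i>\theta$ satisfies
\begin{equation}\label{eq:cross}
x\in V_i\quad\text{and}\quad f_i(x)\le\theta<f_i(x)+w(x).
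\end{equation}

\begin{definition}[Chains and Timelines]
Let $\preceq$ be a reflexive, transitive relation on a finite node set.
A \emph{chain} is a sequence of distinct nodes $x_1\preceq x_2\preceq\cdots$.
To form a \emph{$U$-timeline}, take a maximal family of disjoint chains of $U$ nodes each, called the \emph{long chains}.
The other nodes are \emph{timed}.
The \emph{time} $h(x)\in[U]$ of a timed node is the largest size of a chain of timed nodes that ends at $x$.
\end{definition}

Every chain has fewer than $U$ timed nodes.
If $x,y$ are timed, $x\preceq y$ and $y\not\preceq x$, then $h(x)<h(y)$.

An \emph{increasing transversal} of sets $S_1,\dots,S_k\subseteq[U]$ is a sequence $z_1<\dots<z_k$ with $z_y\in S_y$.
The next lemma holds for all positive integers $U,m,k$, and is proved in Section~\ref{sec:cascade}.

\begin{graybox}
\begin{lemma}[Oblivious Deletion]\label{lem:cascade}
There is a random set $Z\subseteq[U]$, samplable in polynomial time, with $\Pr[z\in Z]\le 4U^{4/5}m^{12}/k$ for every $z$, and with the following property.
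For any fixed sets $S_1,\dots,S_k\subseteq[U]$ of size at most $m$, with probability at least $1/2$ the set $Z$ meets all of their increasing transversals.
\end{lemma}
\end{graybox}

\begin{bluebox}
\textbf{One epoch.}
\begin{enumerate}
\item \emph{Level cuts.} Repeat independently $\lceil 3\mu|P|\ln n\rceil$ times: choose $i\in P$ and $\theta\in[0,\Delta)$ uniformly, and delete all nodes satisfying \eqref{eq:cross}.

\item \emph{Small components.} Delete further nodes, as in the proof of Lemma~\ref{lem:prep}, until every component has diameter at most $1$.
Call the result $G_1$, and write $x\preceq y$ if $x$ reaches $y$ in $G_1$.

\item \emph{Oblivious cut.} Compute a $U$-timeline of $\preceq$.
Call a node \emph{heavy} if it is timed and has weight at least $L/(\lambda U)$.
Draw $\lceil3\log_2n\rceil$ independent sets from Lemma~\ref{lem:cascade}, and delete each heavy node whose time lies in one of them.
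Call the result $G_2$.

\item \emph{Witnesses.} A \emph{witness} for $i$ is a sequence $x_1,\dots,x_{3\ell}$ of nodes of $V_i$ in which each $x_a$ reaches $x_{a+1}$ in $G_2$ and $f_i(x_{a+1})\ge f_i(x_a)+2$.
Greedily build a maximal multiset $\Pi_i$ of witnesses for $i$ that uses each node $v$ at most $\mult(v)$ times.
Let $V_i'$ be the set of nodes used exactly $\mult(v)$ times.

\item Output $G_2$, $\Delta/2$, and the sets $V_i'$.
\end{enumerate}
\end{bluebox}

Timelines and witnesses are found by longest-path computations in acyclic graphs, so an epoch takes polynomial time.
Let $\Pi$ be the disjoint union of the $\Pi_i$.

\begin{lemma}\label{lem:state}
The output is a state of mass at most $3\ell|\Pi|$.
\end{lemma}
\begin{proof}
The mass bound holds because $\mult(V_i')\le3\ell|\Pi_i|$.
Suppose some $s_i\leadsto t_i$ path in $G_2$ has length less than $\Delta/2$ under $w\cdot1_{V_i'}$.
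For $\theta\in[0,\Delta)$, let $x(\theta)$ be the node just before its first node with $f_i>\theta$.
By \eqref{eq:cross}, the values $\theta$ with $x(\theta)\notin V_i'$ have total length more than $\Delta/2\ge9\ell$.
Averaging over residues modulo $3$ gives $3\ell$ such values that are pairwise at least $3$ apart.
By \eqref{eq:cross}, their nodes form a witness that avoids $V_i'$. This contradicts maximality.
\end{proof}

\subsection{Bounding Cut Cost}

The \emph{measure} of a set of demands or witnesses is $\mu$ times its cardinality.

\begin{lemma}\label{lem:prep}
Steps 1 and 2 have expected cost $\lesssim n$. With probability at least $1-1/n$, the following hold.
\begin{enumerate}
\item[(P1)] For all $x\preceq y$ and $\sigma>0$, the demands $i$ with $f_i(y)\ge f_i(x)+\sigma$ have measure at most $L/\sigma$.
\item[(P2)] If $x\preceq y\preceq x$, then $|f_i(x)-f_i(y)|\le1$ for all $i$.
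\end{enumerate}
\end{lemma}
\begin{proof}
One level cut has expected cost at most $M/(|P|\Delta)\le 2n/\Delta$, so Step 1 has expected cost $O(nL\log n/\Delta)\lesssim n$.
If a pair $(x,y)$ violates the inequality in (P1) for some $\sigma$, then each level cut meets all $x\leadsto y$ paths with probability at least $L/(\mu|P|\Delta)\ge1/(\mu|P|)$.
So $x\preceq y$ has probability at most $n^{-3}$, and a union bound gives (P1).

Step 2 is standard region growing (see \cite{LR99,Sey95,BFHL25}).
Suppose a component $H$ has nodes with $\dist_H(x,y)>1$.
Consider the ball of radius $1/3$ around $x$ in $H$, and the one around $y$ in the reversal of $H$.
They are disjoint, since $w\le1/3$.
By symmetry, assume that the first has at most half the nodes of $H$, and write $B(a)$ for the ball of radius $a$ around $x$.
Divide $[0,1/3]$ into $\lceil\log_2 2n\rceil$ equal intervals.
One of them, say $[a,b]$, has $\mult(B(b))\le2\,\mult(B(a))$.
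Choose $\theta\in[a,b)$ uniformly, and delete the nodes $z$ with $\dist_H(x,z)\le\theta<\dist_H(x,z)+w(z)$.
The expected cost is $O(\log n)\,\mult(B(a))$, which we charge to the nodes of $B(a)$.
Each of them is now deleted or lies in a component of at most half the previous size.
So each node is charged $O(\log n)$ times, and the total is $O(n\log^2n)$.
When no such $H$ remains, (P2) holds.
\end{proof}

\begin{definition}[Thin Pairs]
A pair $(u,v)$ is \emph{thin} if there are sets $S_1,\dots,S_k\subseteq[U]$ of size at most $m$ such that every $u\leadsto v$ path in $G_1$ contains heavy nodes whose times form an increasing transversal of these sets.
\end{definition}

\begin{graybox}
\begin{lemma}[Thin Witness]\label{lem:thin}
If (P1) and (P2) hold and $3\ell|\Pi|>M/\lambda$, then some witness contains a node $u$ and a later node $v$ such that $(u,v)$ is thin.
\end{lemma}
\end{graybox}

\begin{proof}[Proof of Lemma~\ref{lem:main}, assuming Lemmas~\ref{lem:cascade} and~\ref{lem:thin}]
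The thin pairs, and one choice of sets for each, can be fixed before the random draws of Step 3.
So with probability at least $1-1/n$, no thin pair is connected in $G_2$.
Witnesses are connected in $G_2$.
By Lemmas~\ref{lem:state}, \ref{lem:prep} and~\ref{lem:thin}, the new mass is therefore at most $M/\lambda$ with probability at least $1-2/n$.

The heavy nodes have total cost at most $n\lambda U/L$. Hence the expected cost of Step 3 is at most
\[
O(\log n)\cdot\frac{U^{4/5}m^{12}}{k}\cdot\frac{n\lambda U}{L}
=\lambda^{O(1)}n\cdot\frac{(\kappa^4L)^{4/5}\,\kappa^{36}\,\kappa^4}{L}
=\lambda^{O(1)}n\cdot\left(\frac{\kappa^{216}}{L}\right)^{1/5}=\lambda^{O(1)}n .
\]
By Markov's inequality, with probability at least $1/2$ the epoch costs $\lambda^{O(1)}n$ and reduces the mass to at most $M/\lambda$.
Both conditions can be checked, so we rerun each epoch from its initial state until they hold.
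Summing over the epochs proves the lemma.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:cascade} and the Cascade}\label{sec:cascade}

Enlarge $[U]$ to $[2^d]$ with $2^d<2U$.
Independently for each dyadic interval of size at least $2$, give its two halves the factors $3/4$ and $3/2$ in a uniformly random order.
For $z$ in a dyadic interval $B$, let $\xi_B(z)$ be the product of the factors of the dyadic intervals that contain $z$ and lie strictly inside $B$.
Write $\xi=\xi_{[2^d]}$, and set
\[
\eps=4U^{4/5}m^{12}/k,\qquad Z=\{z\in[U]:\xi(z)\le\eps\}.
\]
The reciprocals $4/3$ and $2/3$ have mean $1$.
So $\mathbb E[1/\xi(z)]=1$, and $\Pr[z\in Z]\le\eps$.

Fix $S_1,\dots,S_k$.
For a dyadic interval $B$ and a nonempty interval $I\subseteq[k]$, let $\Psi(B,I)$ be the maximum of $\min_{y\in I}\xi_B(z_y)$ over all increasing transversals $(z_y)_{y\in I}$ of the sets $S_y\cap B$.
It is $0$ if there is no transversal. Also let
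\[
R(B,I)=\sum_{y\in I}|S_y\cap B|^{-12}\in(0,\infty].
\]

\begin{lemma}\label{lem:recursion}
$\mathbb E[\Psi(B,I)]\le|B|^{4/5}/R(B,I)$.
\end{lemma}
\begin{proof}
If some $S_y\cap B$ is empty, then $\Psi=0$. So assume that $R=R(B,I)$ is finite.
If $|B|=1$, then either $|I|\ge2$ and $\Psi=0$, or $|I|=1$ and $\Psi=R=1$.

Otherwise, let $B_1,B_2$ be the left and right halves of $B$, with factors $\gamma_1,\gamma_2$.
Fix $y\in I$.
A transversal with $z_y\in B_1$ has all earlier terms in $B_1$, and one with $z_y\in B_2$ has all later terms in $B_2$. Hence
\[
\Psi(B,I)\le\gamma_1\Psi(B_1,I_{\le y})+\gamma_2\Psi(B_2,I_{\ge y}).
\]
Put $F_1(y)=R(B_1,I_{\le y})/R$ and $F_2(y)=R(B_2,I_{\ge y})/R$.
The factors inside $B_1$ and $B_2$ are independent of $(\gamma_1,\gamma_2)$.
So by induction it suffices to choose $y$, as a function of $(\gamma_1,\gamma_2)$, such that
\begin{equation}\label{eq:step}
\mathbb E\left[\frac{\gamma_1}{F_1(y)}+\frac{\gamma_2}{F_2(y)}\right]\le2^{4/5}.
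\end{equation}

Let $y_1$ be the largest index with $F_2(y_1)\ge64$, and let $y_2$ be the smallest with $F_1(y_2)\ge64$.
Put $a=F_1(y_1)$ and $b=F_2(y_2)$, taking the value $0$ if the index does not exist.
By convexity,
\[
|S_y\cap B_1|^{-12}+|S_y\cap B_2|^{-12}\ge2^{13}\,|S_y\cap B|^{-12}.
\]
So the indices with $F_1(y)<64$ and $F_2(y)<64$ contribute at most $128R/2^{13}=R/64$ to $R$.
The indices up to $y_1$ contribute at most $aR$, and those from $y_2$ on contribute at most $bR$.
Thus $a+b\ge s:=63/64$. By symmetry, assume $a\ge b$.

If $a\ge2s/3$, always choose $y_1$.
The left side of \eqref{eq:step} is then at most $\frac98(\frac1a+\frac1{64})\le\frac{27}{16s}+\frac9{512}$.

Otherwise $s/2\le a<2s/3$, so $b>0$ and $\frac1a+\frac1b\le\frac1a+\frac1{s-a}\le\frac9{2s}$.
Choose $y_1$ when $\gamma_1=3/4$, and $y_2$ when $\gamma_2=3/4$.
The left side is then at most $\frac38(\frac1a+\frac1b)+\frac3{128}\le\frac{27}{16s}+\frac3{128}$.

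In both cases the bound is at most $\frac{12}7+\frac3{128}<1.74<2^{4/5}$.
\end{proof}

We have $R([2^d],[k])\ge k/m^{12}$, and a transversal that avoids $Z$ forces $\Psi([2^d],[k])>\eps$.
By Lemma~\ref{lem:recursion} and Markov's inequality, this has probability at most $(2U)^{4/5}m^{12}/(k\eps)\le1/2$.
This proves Lemma~\ref{lem:cascade}.

\subsection{Proof of Lemma~\ref{lem:thin} and Steep Nodes}

For the rest of Section~\ref{sec:upper} we assume the hypotheses of Lemma~\ref{lem:thin}, and the argument is deterministic.
Since $M/\lambda<3\ell|\Pi|\le M$, we have
\begin{equation}\label{eq:size}
nL/\lambda<3\ell\mu|\Pi|\le nL,\qquad\text{and so}\qquad n/\lambda\le\mu|\Pi|\lesssim n.
\end{equation}
We first show that, with few exceptions, the functions $f_i$ are nearly nonincreasing along any chain.

\begin{lemma}[Steep Nodes]\label{lem:chain}
Let $C$ be a chain and let $\sigma>0$.
For each demand $i$, one can declare some nodes of $C$ \emph{steep} for $i$ so that the following hold.
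\begin{enumerate}
\item[(a)] Each node is steep for a set of demands of measure $\lesssim L/\sigma$.
\item[(b)] If $x\preceq y$ lie in $C$ and are not steep for $i$, then $f_i(y)\le f_i(x)+2\sigma+1$.
\item[(c)] Fix any node $u$ and any $\tau\ge2\sigma$.
The demands $i$ for which $C$ has a non-steep node $y\succeq u$ with $f_i(y)\ge f_i(u)+\tau$ have measure $\lesssim L/\tau$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use the usual two-hop shortcutting of a path (see \cite{Ras10}).
Make the middle node of $C$ a \emph{hub} of every node of $C$, and recurse on both sides of it.
Each node gets $O(\log n)$ hubs, and any two nodes share a hub that lies weakly between them.
Declare $x$ steep for $i$ if, for some hub $z$ of $x$, the function $f_i$ rises by more than $\sigma$ from the earlier of $x,z$ to the later.

Part (a) follows from (P1).
For (b), use a shared hub if $x$ precedes $y$ in $C$, and use (P2) otherwise.
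For (c), let $e$ be the first node of $C$ with $e\succeq u$.
Given $i$ and $y$, let $z$ be a shared hub between $e$ and $y$.
Then $z\succeq u$ and $f_i(z)\ge f_i(y)-\sigma\ge f_i(u)+\tau/2$.
Since $e$ has $O(\log n)$ hubs, (P1) applied to the pairs $(u,z)$ gives the bound.
\end{proof}

For a witness $\pi=(x_1,\dots,x_{3\ell})$, the first $\ell$ nodes form its \emph{prefix} and the last $\ell$ form its \emph{suffix}. Put
\[
u_\pi=x_\ell,\qquad v_\pi=x_{2\ell+1},\qquad I_\pi=\{x\in V(G_1):u_\pi\preceq x\preceq v_\pi\}.
\]
For $\pi\in\Pi_i$ we have $f_i(v_\pi)\ge f_i(u_\pi)+2\ell$.

\begin{graybox}
\begin{lemma}[Bounded Overlap]\label{lem:overlap}
There is $\Pi^*\subseteq\Pi$ with $|\Pi^*|\ge|\Pi|/2$ such that, for each demand $i$, each node lies in at most $m/\lambda^2$ of the sets $I_\pi$ with $\pi\in\Pi^*\cap\Pi_i$.
\end{lemma}
\end{graybox}

\begin{proof}[Proof of Lemma~\ref{lem:thin}, assuming Lemma~\ref{lem:overlap}]
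Apply Lemma~\ref{lem:chain} with $\sigma=m$ to each of the at most $n/U$ long chains from Step 3.
For $\pi\in\Pi_i$, define:
\begin{itemize}
\item $A_\pi=|I_\pi\cap V_i|$;
\item $T_\pi$, the number of nodes of $I_\pi$ that are steep for $i$;
\item $N_\pi$, the number of long chains with a non-steep node $y\succeq u_\pi$ such that $f_i(y)\ge f_i(u_\pi)+\ell$.
\end{itemize}

\emph{Choosing the witness.}
Lemma~\ref{lem:overlap} and Lemma~\ref{lem:chain}(a) give
\[
\mu\sum_{\pi\in\Pi^*}A_\pi\le\frac m{\lambda^2}\,\mu M=\frac{mnL}{\lambda^2},
\qquad
\mu\sum_{\pi\in\Pi^*}T_\pi\lesssim\frac m{\lambda^2}\cdot\frac{nL}m .
\]
A chain counted by $N_\pi$ meets the condition of Lemma~\ref{lem:chain}(c), with $\tau=\ell$, for each of the $\ell$ nodes $u$ in the prefix of $\pi$.
Each $u$ lies on at most $\mult(u)$ witnesses per demand.
Hence $\ell\mu\sum_\pi N_\pi\lesssim n\cdot n/U$.

By \eqref{eq:size}, $\mu|\Pi^*|\ge n/(2\lambda)$.
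Choose a witness $\pi\in\Pi^*$, say for demand $i$, at which all three quantities are at most four times their averages over $\Pi^*$. Then
\begin{equation}\label{eq:chosen}
A_\pi\le\frac{8mL}\lambda,\qquad T_\pi\lesssim\frac L\lambda,\qquad N_\pi\lesssim\frac{\lambda n}{UL}=\frac L{\lambda m}.
\end{equation}
Write $u=u_\pi$ and $v=v_\pi$, and let $Y$ be the set of heavy nodes in $I_\pi\cap V_i$.

\emph{An auxiliary distance.}
Form a graph $H$ on $I_\pi$ as follows.
Each edge $(x,y)$ of $G_1[I_\pi]$ is an arc, with toll $1$ if $x\in Y$ and toll $0$ otherwise.
Add arcs of toll $1$, in both directions, between any two nodes of one component of $G_1$.
Every arc raises $f_i$ by at most $1$.
Let $g(x)$ be the least total toll of a $u\leadsto x$ path in $H$.
We claim that $g(v)\ge\ell/2$.

Take a simple $u\leadsto v$ path of least toll, and keep the part after its last node with $f_i<f_i(u)+\ell$.
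This part is a chain, and $f_i$ rises along it by at least $\ell-1$.
Walk along it.
At a non-steep node of a long chain $C$, jump to the last non-steep node of $C$ on the path, and then take the next arc, if there is one.
There are at most $N_\pi$ such moves, and each raises $f_i$ by at most $2m+2$ by Lemma~\ref{lem:chain}(b).
Every other arc that we take has toll $1$, or leaves a steep node, or is an edge of $G_1$ leaving a timed node outside $Y$.
There are fewer than $U$ arcs of the last kind, and each raises $f_i$ by at most $L/(\lambda U)$. Therefore
\[
\ell-1\le g(v)+(2m+2)N_\pi+T_\pi+L/\lambda=g(v)+o(\ell),
\]
which proves the claim.

\emph{The layers.}
For each even integer $0\le y<\ell/2$, let $Y_y=\{x\in Y:g(x)=y\}$.
A $u\leadsto v$ path in $G_1$ stays in $I_\pi$, and the node just before its first node with $g>y$ lies in $Y_y$.
These nodes occur in order of $y$.
They lie in distinct components, because $g$ varies by at most $1$ on a component, so their times strictly increase.
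There are at least $\ell/4$ sets $Y_y$.
By \eqref{eq:chosen}, at most $8L/\lambda=o(\ell)$ of them have more than $m$ nodes.
Taking $h(Y_y)$ for $k$ of the others shows that $(u,v)$ is thin.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:overlap}}

In this subsection, replace each node $v$ of $G_1$ by $\mult(v)$ copies, which inherit $\preceq$ and the values $f_i$.
Distribute the copies so that the witnesses of each single demand are pairwise disjoint.
There are at most $2n$ nodes, and (P1), (P2) and Lemma~\ref{lem:chain} still hold.

An \emph{incidence} is a pair $(\pi,x)$ with $x\in\pi\in\Pi$.
The measure of a set of incidences is again $\mu$ times its cardinality.
For a node set $S$, let $\rich(S,r)$ be the measure of the incidences $(\pi,x)$ with $x\in S$ and $|\pi\cap S|\ge r$.
We need the following local form of the triangle bound of \cite{BS26}.

\begin{lemma}[Rich Witnesses]\label{lem:rich}\leavevmode
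\begin{enumerate}
\item[(a)] If $S$ is a union of at most $b$ disjoint chains, $r\ge8$ and $1\le b\le r^2$, then $\rich(S,r)\lesssim|S|L\sqrt b/r$.
\item[(b)] If $r\ge16$ is even and $S$ is any set with $|S|\le r^3/8$, then $\rich(S,r)\lesssim|S|L\sqrt{|S|/r^3}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Apply Lemma~\ref{lem:chain} to each chain with $\sigma=r/(8\sqrt b)\in[1/8,r/8]$.
Consider first the witnesses for which at least half of the nodes in $S$ are steep for their own demand.
By Lemma~\ref{lem:chain}(a), these contribute $\lesssim|S|L/\sigma$, as required.

Let $\pi\in\Pi_i$ be any other witness with $r'=|\pi\cap S|\ge r$, and let $u$ be one of its first $\lceil r'/8\rceil$ nodes in $S$.
At least $r'/2-r'/4-1\ge r/8$ non-steep nodes $y$ come $r'/8$ or more places after $u$ in $\pi\cap S$.
Each of them has $f_i(y)\ge f_i(u)+r/4$.
By Lemma~\ref{lem:chain}(b), one chain holds $O(\sigma)$ of them, so they meet $\Omega(r/\sigma)=\Omega(\sqrt b)$ chains.
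For a fixed $u$, Lemma~\ref{lem:chain}(c) with $\tau=r/4$ shows that this happens for demands of measure $\lesssim b(L/r)/\sqrt b$.
The pairs $(\pi,u)$ make up at least an eighth of the incidences still to be counted, so summing over $u\in S$ proves (a).

(b) We may assume $|S|\ge r$.
Let $S'$ be the union of a maximal family of disjoint chains of $r/2$ nodes in $S$.
Each witness has fewer than $r/2$ nodes in $S\setminus S'$, so $\rich(S,r)\le2\,\rich(S',r/2)$.
Now apply (a) with $b=2|S|/r$.
\end{proof}

Our goal is to bound the set of nodes that are reachable from a typical node $u$ and have a much larger value of $f_i$.
By (P1), few witnesses enter this set.
By Lemma~\ref{lem:rich}, few witnesses stay in it for long, provided that it is already known to be moderately small.
We will use these facts to improve the size bound one scale at a time.

Call a set of incidences \emph{negligible} if it is an $o(1)$ fraction of all incidences.
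By \eqref{eq:size}, it suffices that the set has measure $\lesssim nL/\lambda^2$, or that it has $\lesssim L/\lambda$ incidences per witness on average.

\paragraph{A Shorter Timeline.}
Take a $U_0$-timeline with $U_0=\lambda^6\kappa L$. From now on, times refer to this timeline.
By (P2), times strictly increase along the timed nodes of a witness.
There are at most $2L^2/\lambda^6$ long chains.
Lemma~\ref{lem:rich}(a) with $r=L/\lambda$ shows that the incidences on them are negligible.
Let $K_0$ be the set of timed nodes whose incidences have measure at least $L/\lambda^2$.
The incidences outside $K_0$ are then negligible as well.

\paragraph{Scales.}
For $0\le j\le J$, let $r_j=\lambda^{J-j}\cdot\lambda^{21}\kappa^2$, where $J$ is chosen so that $L/\lambda^2<r_0\le L/\lambda$.
Then $1\le J=O(\log^{1/3}n)$.
Partition the times into consecutive \emph{$j$-blocks} of length $\lambda^7\kappa r_j$.
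These partitions are nested, and there are at most $2L/(\lambda r_j)$ blocks at scale $j$.
We identify a block with the set of nodes whose times lie in it.

For $j=1,\dots,J$ we define $K_j\subseteq K_{j-1}$.
An incidence $(\pi,x)$ with $x\in K_{j-1}$ is \emph{$j$-regular} if at least $r_j$ nodes of $\pi\cap K_{j-1}$ precede $x$ in its $j$-block.
The last $r_j$ of these nodes are its \emph{predecessors}.
Let $K_j$ consist of the nodes of $K_{j-1}$ at which at least half of the incidences are $j$-regular.
A witness has at most $2L/\lambda$ incidences in $K_{j-1}$ that are not $j$-regular.
So $K_0\setminus K_J$ holds at most $4JL/\lambda$ incidences per witness on average, which is negligible.

\paragraph{Removing Jumps of $f_i$.}
For each demand $i$ we define sets $K_j^i\subseteq K_j$, starting from $K_0^i=K_0$.
Consider a $j$-regular incidence $(\pi,x)$, where $\pi$ may belong to any demand.
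Call it \emph{calm} for $i$ if at least half of its predecessors $x'$ satisfy
\begin{equation}\label{eq:calm}
x'\in K_{j-1}^i\quad\text{and}\quad f_i(x')\ge f_i(x)-\ell/J.
\end{equation}
Let $K_j^i$ consist of the nodes of $K_j\cap K_{j-1}^i$ at which at least half of the $j$-regular incidences are calm for $i$.

Let $\beta_j$ be the maximum, over $x\in K_j$, of the measure of $\{i:x\notin K_j^i\}$.
If $x\in K_j$ lies in $K_{j-1}^i\setminus K_j^i$, then a random predecessor of a random $j$-regular incidence at $x$ violates \eqref{eq:calm} with probability at least $1/4$.
By (P1), a fixed predecessor violates \eqref{eq:calm} for demands of measure at most $\beta_{j-1}+JL/\ell$.
Hence $\beta_j\le5\beta_{j-1}+4JL/\ell$, and so $\beta_J\lesssim1$.
Thus the incidences $(\pi,x)$ with $\pi\in\Pi_i$ and $x\notin K_J^i$, taken over all $i$, are negligible.

\paragraph{Typical Pairs.}
For a demand $i$ and a node $u$, define the decreasing sequence of sets
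\[
A_j=A_j(i,u)=\{x\in K_j^i:\ x\succeq u,\ \ f_i(x)\ge f_i(u)+\ell+j\ell/J\},\qquad 0\le j\le J.
\]
For $j\ge1$, call an incidence $(\pi,x)$ a \emph{$j$-entry} if $x$ is among the first $r_j$ nodes of $\{y\in\pi\cap K_{j-1}:y\succeq u\}$ and $f_i(x)\ge f_i(u)+\ell$.
Let $E_j(i,u)$ be the measure of the $j$-entries.
For fixed $u$, (P1) and \eqref{eq:size} give $\mu\sum_i|A_0(i,u)|\lesssim n$ and $\mu\sum_iE_j(i,u)\lesssim nr_j$.
Call $(i,u)$ \emph{typical} if
\[
|A_0(i,u)|\le\lambda^2n/L\qquad\text{and}\qquad E_j(i,u)\le\lambda^2nr_j/L\quad\text{for all }1\le j\le J.
\]
For each $u$, the demands $i$ with $(i,u)$ atypical have measure $\lesssim L/\lambda^2$.
So the incidences $(\pi,u)$ with $\pi\in\Pi_i$ and $(i,u)$ atypical are negligible.

\begin{lemma}\label{lem:future}
If $(i,u)$ is typical, then one can discard $o(\ell)$ times so that at most $8\lambda^{25}\kappa^3L$ nodes of $A_J(i,u)$ remain.
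\end{lemma}
\begin{proof}
For $j=1,\dots,J$ in order, discard every remaining $j$-block $B$ with $|A_{j-1}\cap B|>r_j^3/\lambda^8$.
Let $a_j$ be the number of nodes of $A_j$ that remain after stage $j$. We show by induction that
\begin{equation}\label{eq:aj}
a_j\le8\lambda^4\kappa Lr_j.
\end{equation}
For $j=0$, we have $a_0\le\lambda^2\kappa L^2\le\lambda^4\kappa Lr_0$.

Let $B$ be a $j$-block that remains after stage $j$, and put $S=A_{j-1}\cap B$.
At each node $x\in A_j\cap B\subseteq S$, the calm $j$-regular incidences have measure at least $L/(4\lambda^2)$.
Consider one such incidence $(\pi,x)$.
If some predecessor is not $\succeq u$, then $(\pi,x)$ is a $j$-entry.
Otherwise \eqref{eq:calm} places half of the predecessors in $S$, so $(\pi,x)$ is counted by $\rich(S,r_j/2)$.
Lemma~\ref{lem:rich}(b) gives $\rich(S,r_j/2)\lesssim|S|L/\lambda^4$, so $\rich(S,r_j/2)\le|S|L/(8\lambda^3)$.
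Summing over the remaining blocks,
\[
a_j\le\frac{4\lambda^2}L\left(E_j(i,u)+\frac{a_{j-1}L}{8\lambda^3}\right)\le4\lambda^4\kappa Lr_j+\frac{a_{j-1}}{2\lambda}.
\]
Since $r_{j-1}=\lambda r_j$, this proves \eqref{eq:aj}. The case $j=J$ is the claimed bound on the remaining nodes.

The number of times discarded at stage $j$ is at most
\[
\frac{\lambda^8a_{j-1}}{r_j^3}\cdot\lambda^7\kappa r_j\le\frac{8\lambda^{20}\kappa^2L}{r_j}.
\]
These bounds sum to at most $16L/\lambda=o(\ell)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:overlap}]
Put $\pi\in\Pi_i$ into $\Pi^*$ if $(i,u)$ is typical for some $u$ in its prefix, and at least $\ell/2$ nodes of its suffix lie in $K_J^i$.
Every excluded witness has at least $\ell/2$ incidences in the negligible sets above, so $|\Pi^*|=(1-o(1))|\Pi|$.

Fix a demand $i$ and a node $x$, and suppose that $\mathcal Q=\{\pi\in\Pi^*\cap\Pi_i:x\in I_\pi\}$ is nonempty.
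Choose $\pi\in\mathcal Q$ minimizing $f_i(u_\pi)$, and choose $u$ in its prefix with $(i,u)$ typical.
Every $\pi'\in\mathcal Q$ satisfies
\[
u\preceq x\preceq v_{\pi'}\qquad\text{and}\qquad f_i(v_{\pi'})\ge f_i(u_{\pi'})+2\ell\ge f_i(u)+2\ell .
\]
So at least $\ell/2$ nodes of the suffix of $\pi'$ lie in $A_J(i,u)$.
They have distinct times, so at least $\ell/3$ of them remain in Lemma~\ref{lem:future}.
The witnesses in $\mathcal Q$ are disjoint. Hence
$|\mathcal Q|\le24\lambda^{25}\kappa^3L/\ell\le\lambda^{26}\kappa^3=m/\lambda^2$.
\end{proof}

This completes the proof of Theorem~\ref{thm:upper}.

\section{Proof of the Lower Bound}\label{sec:lower}

\subsection{Intuition for the Construction}

Chuzhoy and Khanna \cite{CK09} combine two ingredients; see \cite{BHT23} for a modular account.
A system of vectors, like those in Hesse's shortcut lower bound \cite{Hesse03}, confines the paths of each demand to one line.
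A random gadget at each point of the line makes these paths hard to cut.
Each demand thus lives on a grid, whose columns are the points of the line and whose rows are the nodes of the gadget.

We keep this division of labor and make two changes.
First, we build the grids recursively, so that nearby directions share their small pieces.
This follows Bodwin and Hoppenworth \cite{BH23}, who used overlapping paths to improve lower bounds for shortcut sets.
Second, we take the directions from a two-dimensional paraboloid and place the rows in its tangent planes.
The gadget then needs no coordinate of its own.
Paths of $L$ nodes will fit into one time coordinate and three space coordinates, each of range $L^{1+o(1)}$.

\subsection{The Construction}

Let $D$ be a sufficiently large integer, and set
\[
q=2^D,\quad B=4q,\quad Q=B^2,\quad K=\lfloor Q/D^4\rfloor,\quad L=K^D,\quad S=30DB,\quad N=5SDB^{2D+2}.
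\]
For $0\le j\le D$, a \emph{$j$-direction} is a point $\psi=\sum_{i=1}^je_iB^{-i}$ with digits $e_i\in\{0,\dots,q-1\}^2$.
Write $\psi_i$ for its truncation to $i$ digits, and $|\cdot|$ for the Euclidean norm.
For any $D$-direction $\theta$,
\begin{equation}\label{eq:digits}
\|\theta-\theta_i\|_\infty\le\tfrac14B^{-i},\qquad\text{and}\qquad|\theta-\psi|\ge\tfrac34B^{-i}\ \text{ for every $i$-direction }\psi\ne\theta_i .
\end{equation}
Let $\Lambda_j=(B^{j+1}\ZZ)^2\times\ZZ$, which contains $N\ZZ^3$.
For $j\ge1$, a $j$-direction $\psi$ and $z\in\ZZ^2$, define the \emph{step} and \emph{row} vectors
\[
s_j(\psi)=SB^{2j}\,(\psi,\ |\psi|^2),\qquad \rho_j(\psi,z)=B^j\,(z,\ 2\langle\psi,z\rangle).
\]
Both lie in $\Lambda_{j-1}$.
The row vectors with $z\in\{0,\dots,B-1\}^2$ represent each coset of $\Lambda_j$ in $\Lambda_{j-1}$ exactly once.

\begin{bluebox}
\textbf{Cells.}
A \emph{$j$-cell} is a triple $(\psi,\tau,a)$, where $\psi$ is a $j$-direction, $0\le\tau<Q^{D-j}$ is an integer, and $a\in\Lambda_j/N\ZZ^3$.
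For $j\ge1$, its \emph{children} are the $Q^2$ distinct $(j-1)$-cells
\[
\bigl(\psi_{j-1},\ \tau',\ a+\tau's_j(\psi)+\rho_j(\psi,z)\bigr),\qquad Q\tau\le\tau'<Q(\tau+1),\quad z\in\{0,\dots,B-1\}^2 .
\]
The $Q$ children with a given $\tau'$ form a \emph{column}, and the columns are ordered by $\tau'$.

\medskip\noindent
\textbf{Nodes.}
The node set $V$ is the set of $0$-cells. The node $(0,t,a)$ has \emph{time} $t$ and \emph{position} $a$.
The nodes of a cell are the $0$-cells descended from it.

\medskip\noindent
\textbf{Levels.}
For every cell $C$ and child $C'$, choose an independent uniform \emph{label} $b(C,C')\in\{0,\dots,K-1\}$.
A node has level $0$ in its own $0$-cell.
If $C$ is a $j$-cell and $v$ is a node of its child $C'$, set $\lev_C(v)=b(C,C')K^{j-1}+\lev_{C'}(v)$.

\medskip\noindent
\textbf{Edges.}
A cell $C$ \emph{creates} the edge $(u,v)$ whenever $u$ lies in an earlier column of $C$ than $v$ and $\lev_C(v)=\lev_C(u)+1$.

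\medskip\noindent
\textbf{Demands.}
For each $D$-cell $C$, all pairs $(u,v)$ with $\lev_C(u)=0$ and $\lev_C(v)=L-1$ are demands.
\end{bluebox}

By the coset property, a $(j-1)$-cell has exactly one parent for each of the $q^2$ extensions of its direction.
So the $j$-cells of any fixed direction partition $V$, and levels are well defined.
Edges increase time, so the graph is acyclic.

\begin{graybox}
\begin{lemma}[Demands are Far Apart]\label{lem:far}
For every choice of labels, every path joining a demand pair has exactly $L$ nodes.
\end{lemma}
\begin{lemma}[Cuts are Large]\label{lem:robust}
For some choice of labels, deleting any set of at most $|V|/2$ nodes leaves some demand pair connected.
\end{lemma}
\end{graybox}

\begin{proof}[Proof of Theorem~\ref{thm:lower}, assuming Lemmas~\ref{lem:far} and~\ref{lem:robust}]
Give every node cost $1$.
Weight $1/(L-2)$ on every node is a fractional cut, while an integral cut costs more than $|V|/2$.
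So the gap is at least $(L-2)/2$. We have
\[
|V|=Q^DN^3/B^2=2^{8D^2+O(D)},\qquad L=2^{2D^2-O(D\log D)} .
\]
For the edge version, split each node into an edge of cost $1$ that carries its weight, and give the original edges cost $|V|$ and weight $0$.
For a general $n$, take the largest $D$ with $2|V|\le n$ and add isolated nodes.
This gives the stated bound, with $W\le|V|/(L-2)=n^{3/4+o(1)}$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:far}}

A node $v$ of a $j$-cell $(\psi,\tau,a)$, with time $t(v)$, has position
\[
a+\sum_{i=1}^j\Bigl(\lfloor t(v)/Q^{i-1}\rfloor\,s_i(\psi_i)+\rho_i(\psi_i,z_i(v))\Bigr)
\]
for unique rows $z_1(v),\dots,z_j(v)$.
For two nodes $u,v$ of this cell, define their \emph{displacement}
\begin{equation}\label{eq:disp}
\delta=\sum_{i=1}^j\Bigl(k_i\,s_i(\psi_i)+\rho_i\bigl(\psi_i,z_i(v)-z_i(u)\bigr)\Bigr)\in\ZZ^3,
\qquad k_i=\Bigl\lfloor\frac{t(v)}{Q^{i-1}}\Bigr\rfloor-\Bigl\lfloor\frac{t(u)}{Q^{i-1}}\Bigr\rfloor .
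\end{equation}
Note that $k_i=0$ for $i>j$.
The displacement is congruent modulo $N$ to the difference of the positions.
It is additive within a cell, and it does not change if it is computed in an ancestor of the cell.
If the cell creates the edge $(u,v)$, then $k_i\ge1$ for all $i\le j$.

Fix a $D$-cell $C$ of direction $\theta$, and a path between two of its nodes.
For each edge of the path, fix a cell that creates it, and compute its displacement in that cell.

\paragraph{No Wraparound.}
In \eqref{eq:disp}, the vector $s_i$ has sup norm at most $SB^{2i}$, and the row term has sup norm at most $B^{i+1}\le B^{2i}$.
The values $k_i$ of the edges sum to the value $k_i$ of the two endpoints, which is less than $Q^{D-i+1}$.
So the sum of the edge displacements has sup norm at most $2SDB^{2D+2}<N/2$.
The same bound holds for the displacement of the endpoints in $C$.
These two vectors are congruent modulo $N$, so they are equal.

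\paragraph{Excess.}
For $(x,y)\in\mathbb R^2\times\mathbb R$, let $\phi(x,y)=y-2\langle\theta,x\rangle$. Then
\[
\phi(s_i(\psi_i))=SB^{2i}\bigl(|\psi_i-\theta|^2-|\theta|^2\bigr),\qquad \phi(\rho_i(\psi_i,z))=2B^i\langle\psi_i-\theta,z\rangle .
\]
Define the \emph{excess} of \eqref{eq:disp} to be $\phi(\delta)-\sum_ik_i\,\phi(s_i(\theta_i))$.
By the previous paragraph, the excesses of the edges sum to the excess of the endpoints in $C$.

If $\psi_i=\theta_i$, then by \eqref{eq:digits} the index $i$ contributes at most $B$ to the excess in absolute value.
In particular, two nodes of a $D$-cell of direction $\theta$ have excess in $[-DB,DB]$.
If instead $\psi_i\ne\theta_i$ and $k_i\ge1$, put $\xi=B^i|\psi_i-\theta|\ge3/4$.
The index $i$ then contributes at least
\[
S\left(\xi^2-\tfrac18\right)-2\sqrt2\,B\xi\ \ge\ \left(\tfrac S2-4B\right)\xi^2\ \ge\ 6DB .
\]

Call an edge \emph{aligned} if its creator is a $j$-cell of direction $\theta_j$, for some $j$.
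By these estimates, every other edge has excess at least $5DB$.
A run of consecutive aligned edges stays in one $D$-cell of direction $\theta$, so its total excess is at least $-DB$.
If the path had $p\ge1$ edges that are not aligned, its total excess would be at least $5pDB-(p+1)DB>DB$, which is impossible.

So every edge is aligned, and hence is created by $C$ or by a descendant of $C$.
Each such edge raises $\lev_C$ by exactly $1$. The lemma follows. \qed

\subsection{Proof of Lemma~\ref{lem:robust}}

Let $\eta=1/(10D)$, and let $M_j$ be the number of $j$-cells.
Counting parent--child pairs gives $M_{j-1}=M_jQ^2/q^2=16QM_j$.
Given a set $\mathcal A$ of $(j-1)$-cells, call a $j$-cell \emph{supplied} if at least $2\eta Q^2$ of its children lie in $\mathcal A$.
Call it \emph{linked} if it has children in $\mathcal A$ with labels $0,1,\dots,K-1$, in strictly increasing columns.

\begin{lemma}\label{lem:labels}
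The labels can be chosen so that, for every $j\ge1$ and every $\mathcal A$, at most $\eta M_j$ of the $j$-cells are supplied but not linked.
\end{lemma}
\begin{proof}
Fix $j$ and $\mathcal A$.
A supplied cell has $g=\lceil\eta Q\rceil\ge2K$ columns that each contain at least $\eta Q$ members of $\mathcal A$.
In one such column, the probability that some label is missing from these members is at most $Ke^{-\eta Q/K}\le Ke^{-D^3/10}$.
If the cell is not linked, this happens in at least half of the $g$ columns.
Since $\ln K=O(D)$, that event has probability at most
\[
2^g\bigl(Ke^{-D^3/10}\bigr)^{g/2}\le e^{-QD^2/300}.
\]
Different $j$-cells use independent labels.
So the conclusion fails for $\mathcal A$ with probability at most $2^{M_j}e^{-DQM_j/3000}$.
For large $D$, a union bound over the $2^{16QM_j}$ sets $\mathcal A$, and then over $j$, is less than $1$.
\end{proof}

Fix these labels, and delete a set $X$ of at most $|V|/2$ nodes.
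Call a $j$-cell \emph{alive} if some path that avoids $X$ leads from one of its nodes of level $0$ to one of its nodes of level $K^j-1$.
Let $d_j$ be the fraction of $j$-cells that are not alive, so that $d_0\le1/2$.

Take $\mathcal A$ to be the set of alive $(j-1)$-cells.
A linked $j$-cell is alive, because the edges it creates join the paths of its $K$ chosen children.
All $(j-1)$-cells have the same number of parents, so at most a $d_{j-1}/(1-2\eta)$ fraction of the $j$-cells are not supplied.
Lemma~\ref{lem:labels} now gives $d_j\le d_{j-1}/(1-2\eta)+\eta$. Therefore
\[
d_D\le\frac{1/2+D\eta}{(1-2\eta)^D}\le\frac{3/5}{4/5}<1 .
\]
So some $D$-cell is alive, and one of its demand pairs is still connected.
This proves Lemma~\ref{lem:robust} and completes the proof of Theorem~\ref{thm:lower}. \qed

\end{document}
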